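\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[top=3cm,bottom=2cm,right=2cm,left=2cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\CG}{\mathcal{CG}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ch}{ch}

\title{On the Correlation Gap of Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
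\maketitle

\begin{abstract}
Sample elements independently, with marginals lying in the independent set polytopes of two matroids. How much of the fractional weight can a common independent subset of the sample retain? The worst-case ratio is the correlation gap of matroid intersection, and it equals the best balance of an offline contention resolution scheme. For one matroid the answer is $1-1/e$. For two matroids, the best published lower bound is $(1-e^{-2})/2\approx0.432$, and the Karp--Sipser constant $0.544\ldots$ is an upper bound.

We prove that the ratio exceeds $0.52$ for all pairs of matroids and all weights, and we obtain an efficient $0.52$-balanced scheme. No monotone scheme and no random-order online scheme can match this guarantee. The proof studies the extreme dual solutions of the exact optimum of a Poisson sample.
\end{abstract}

\section{Introduction}\label{sec:intro}

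Let $f\colon2^E\to\R_+$ be a set function and let $x\in[0,1]^E$. Write $R(x)$ for the random set that contains each $e\in E$ independently with probability $x_e$. The \emph{multilinear extension} of $f$ is $F(x)=\E[f(R(x))]$. The \emph{concave extension} $\hat f(x)$ is the largest value of $\E[f(S)]$ over all random sets $S$ with marginals $x$. The \emph{correlation gap} of Agrawal, Ding, Saberi and Ye~\cite{ADSY} compares the two:
\[
\CG(f)\coloneqq\inf_{x\in[0,1]^E}\frac{F(x)}{\hat f(x)}\,,\qquad\text{where } 0/0=1 .
\]

For the weighted rank function of a matroid, the worst case is $1-1/e$~\cite{CCPV}. Husi\'c, Koh, Loho and V\'egh~\cite{HKLV} refined this bound in terms of rank and girth. One of their motivations is contention resolution, a method whose main use is to handle several constraints at once. Once there is more than one matroid, however, even the worst case is unknown.

This paper treats two matroids. Given matroids $\cM_1,\cM_2$ on $E$ and weights $w\in\R_+^E$, let
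\[
\nu_w(S)\coloneqq\max\{w(I): I\subseteq S,\ I\text{ is independent in both }\cM_1\text{ and }\cM_2\}.
\]
Let $\cP$ be the intersection of the two independent set polytopes. Edmonds showed that $\cP$ is integral (see~\cite[Chapter~41]{Schrijver}), so $\CG(\nu_w)$ measures a loss that is caused by independent sampling alone. The function $\nu_w$ is monotone but not submodular, and the arguments for one matroid do not carry over.

\subsection{The Role of Matroid Intersection}

\paragraph{Contention Resolution Schemes}
Given $x\in\cP$, a contention resolution (CR) scheme selects a common independent subset of $R(x)$. It is \emph{$c$-balanced} if every element $e$ is selected with probability at least $cx_e$. Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ} showed that the best possible $c$ is the infimum of $\CG(\nu_w)$ over all weights. Running one scheme for each matroid gives $c=(1-1/e)^2\approx0.3996$. MacRury, Nuti and Vondr\'ak~\cite{MNV} recently obtained $(1-e^{-2})/2\approx0.432$ with a scheme that works online in random order. We know of no better published bound for two arbitrary matroids, even offline.

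Both approaches meet barriers already for two partition matroids, that is, for bipartite matchings. The composition in~\cite{CVZ} produces \emph{monotone} schemes, for which the optimum is $0.476\ldots$~\cite{BZ}. Random-order online schemes cannot exceed $1/2$~\cite{MMG}.

\paragraph{Ex-Ante Relaxations}
In Bayesian mechanism design, the elements are agents with independent random values. Feasibility is often relaxed so that it only has to hold in expectation~\cite{Yan,LS}. The correlation gap bounds how much this \emph{ex-ante relaxation} overestimates the expected optimal welfare.

\paragraph{Matchings in Random Graphs}
For the complete bipartite graph with uniform marginals, the ratio tends to the Karp--Sipser constant $0.544\ldots$~\cite{KS,GL}. Nuti and Vondr\'ak~\cite{NV} matched this value for simple graphs with vanishing marginals, and proved a bound of $0.509$ for all bipartite graphs. Their schemes give priority to edges at vertices of degree one, and the analysis relies on the independence of the edges at different vertices. General matroids offer no such local structure.

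\subsection{Our Results}

Our main theorem passes both barriers for arbitrary matroids.

\begin{theorem}\label{thm:main}
For any two matroids on $E$ and any $w\in\R_+^E$,
\[
\CG(\nu_w)\ \ge\ \frac12+\frac2{97}\ >\ 0.52 .
\]
\end{theorem}

It is the case $t=1$ of a bound for scaled marginals. From now on, $F$ denotes the multilinear extension of $\nu_w$.

\begin{theorem}\label{thm:scaled}
For all $x\in\cP$, $w\in\R_+^E$ and $t\in[0,1]$, we have $F(tx)\ge\varphi(t)\,w^\top x$, where
\[
\varphi(t)\coloneqq\frac{t}{1+t}+\frac{8}{97}\cdot\frac{t^3(2-t)}{(1+t)^2}\,.
\]
\end{theorem}

The corresponding scheme only needs an algorithm for weighted matroid intersection.

\begin{corollary}\label{cor:crs}
For any two matroids and any $x\in\cP$, there is a $0.52$-balanced CR scheme that solves $O(|E|\log|E|)$ instances of weighted matroid intersection.
\end{corollary}

\begin{corollary}\label{cor:exante}
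Let the elements have independent nonnegative values with finite means. The expected maximum value of a common independent set of two matroids is at least $0.52$ times the value of the ex-ante relaxation.
\end{corollary}

The worst-case correlation gap of matroid intersection therefore lies between $0.52$ and $0.5441$ (Proposition~\ref{prop:upper}). We do not determine its exact value. Also, the scheme of Corollary~\ref{cor:crs} is not monotone in general, so our guarantees concern linear objectives and not submodular ones.

\subsection{Our Techniques}

Instead of designing a selection rule, we analyze the exact optimum $I$ of a Poisson sample of intensity $tx$. We derive a differential inequality for its expected weight $V(t)$. This is the pattern of the Poisson clock analyses in~\cite{CCPV,HKLV}, with linear programming duality taking the place of submodularity.

\paragraph{Extreme Dual Solutions}
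A dual solution splits the weight of each $g\in I$ into a price for $\cM_1$ and a price for $\cM_2$. Let $p_g$ and $q_g$ be the smallest possible prices on the two sides, and let $m_g$ be the loss caused by deleting $g$. Then $p_g+q_g+m_g\le w_g$, and the expected sum of the $m_g$ is $tV'(t)$.

\paragraph{Counting Violated Constraints}
The fractional weight is at most the total $\cM_2$-price of $I$, plus the weight that these prices fail to cover. Mecke's formula turns the uncovered weight into a sum over sampled elements. There are three kinds: the elements of $I$, \emph{tight} elements that determine $p$, and \emph{loose} elements. At each price level, the tight elements are no more numerous than the elements of $I$, and the loose elements lie in the span of those elements of $I$. These two facts give the term $t/(1+t)$.

\paragraph{Redundant Tight Elements}
To go further, we show that loose elements cannot use up the mass of this span. Given $I$ and the tight elements, the loose ones form a Poisson process, so their expected rank is large by the bound for a single matroid. Each unit of rank makes a tight element redundant, up to exceptions that we can count. Redundant tight elements are charged to the same span as the loose ones.

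One difficulty is that a loose element may close an alternating cycle, instead of offering a second way to certify a price. Such a cycle forces $p_g+q_g+m_g<w_g$ once the tight element is deleted, and this slack pays for the loss.

\subsection{Further Related Work}

Guruganesh and Lee~\cite{GL} studied the correlation gap of matchings by distributing an optimal dual solution of the sampled graph among its edges. Adamczyk and W{\l}odarczyk~\cite{AW} gave a $1/(k+1)$-balanced random-order scheme for $k$ matroids, which~\cite{MNV} improves to $(1-e^{-k})/k$.

Two general ideas in our proof are borrowed. Counting violated constraints through the sampled constraints that determine a solution is the principle of the sampling lemma in randomized optimization~\cite{CS,GW}. Comparing a random optimum with the optimum after one deletion is central to the analysis of random assignment~\cite{Aldous,Wastlund}.

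\paragraph{Paper Organization}
Section~\ref{sec:prelim} states the classical results that we use, and Section~\ref{sec:poisson} passes to a Poisson sample. Section~\ref{sec:split} describes the dual solutions of a fixed sample. The main bound is proved in Section~\ref{sec:bound}. Section~\ref{sec:apps} contains the corollaries and the upper bound. One calculation is left to the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $S+e$ and $S-e$ for adding and removing one element, $a(S)=\sum_{e\in S}a_e$, and $u^+=\max\{u,0\}$.

\paragraph{Matroids}
Let $r_i$ and $\spn_i$ be the rank function and the closure operator of $\cM_i$. Thus
\[
\cP=\{x\in\R_+^E: x(S)\le r_i(S)\text{ for all }S\subseteq E\text{ and }i=1,2\}.
\]

\begin{theorem}[{Frank~\cite{Frank}; see also~\cite[Chapter~41]{Schrijver}}]\label{thm:frank}
If $I$ is a common independent set of maximum $w$-weight, then there are real vectors $w^1,w^2$ with $w=w^1+w^2$ such that $I$ is an independent set of maximum $w^i$-weight in $\cM_i$, for $i=1,2$.
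\end{theorem}

\paragraph{Poisson Processes}
Let $\mu$ be a finite atomless measure, and let $R_t$ be a Poisson process with intensity $t\mu$, viewed as a random finite set. Mecke's formula~\cite[Chapter~4]{LP} says that, for measurable $h\ge0$ and $k\ge0$,
\begin{equation}\label{eq:mecke}
\E\sum_{K\subseteq R_t,\ |K|=k}h(K,R_t\setminus K)=\frac{t^k}{k!}\int\E\,h(\{e_1,\dots,e_k\},R_t)\,d\mu(e_1)\cdots d\mu(e_k).
\end{equation}
For bounded measurable $h$, expanding $\E\,h(R_t)$ according to $|R_t|$ shows that it is smooth in $t$ and that
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\E\,h(R_t)=\E\int\bigl(h(R_t+e)-h(R_t)\bigr)\,d\mu(e).
\end{equation}

\section{Reduction to a Poisson Sample}\label{sec:poisson}

Fix $x\in\cP$, $w\in\R_+^E$ and $\varepsilon>0$. After deleting the elements with $x_j=0$, neither matroid has a loop.

Let $\Omega=E\times[0,1]$, and let $\mu$ be the product of $x$ with Lebesgue measure. A \emph{point} $e=(j,u)\in\Omega$ has \emph{type} $j$ and weight $w_e\coloneqq w_j+\varepsilon u$. We extend both matroids to $\Omega$ by making all points of type $j$ parallel copies of $j$. The assumption $x\in\cP$ will be used only in the form
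\begin{equation}\label{eq:mass}
\mu(\spn_i(S))\le r_i(S)\qquad\text{for all finite }S\subseteq\Omega\text{ and }i=1,2.
\end{equation}

For finite $R\subseteq\Omega$, let $\nu(R)$ be the maximum weight of a common independent subset. We call $R$ \emph{generic} if no nontrivial integer combination of the weights of its points is zero. A generic set has a unique optimal subset. The Poisson process $R_t$ with intensity $t\mu$ is generic almost surely. Define
\[
V(t)\coloneqq\E\,\nu(R_t),\qquad W\coloneqq\int w_e\,d\mu(e).
\]

\begin{proposition}\label{prop:poisson}
For all $t\in[0,1]$, we have $V(t)\ge\varphi(t)W$.
\end{proposition}

We prove this in Section~\ref{sec:bound}. It implies both theorems.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:scaled}]
Each type $j$ occurs in $R_t$ independently, with probability $1-e^{-tx_j}\le tx_j$. As $\nu_w$ is monotone, $V(t)\le F(tx)+\varepsilon|E|$. Moreover, $W\ge w^\top x$. Letting $\varepsilon\to0$ gives Theorem~\ref{thm:scaled}.

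Now let $x\in[0,1]^E$ be arbitrary, and take a random set attaining $\hat\nu_w(x)$. Replace it by a maximum-weight common independent subset, and let $y$ be the resulting vector of marginals. Then $y\in\cP$, $y\le x$ and $w^\top y=\hat\nu_w(x)$. Hence $F(x)\ge F(y)\ge\varphi(1)\hat\nu_w(x)$, and $\varphi(1)=\frac12+\frac2{97}$.
\end{proof}

\section{Weight Splittings}\label{sec:split}

This section is deterministic. Let $R\subseteq\Omega$ be finite and let $I\subseteq R$ be a common independent set. For any point $e\in\Omega$, let $C_i(e)$ be the minimal subset of $I$ that spans $e$ in $\cM_i$. If $I$ does not span $e$, put $C_i(e)=\{*\}$, where $*$ is a new symbol. Every vector on $I$, including $w$, is given the value $0$ at $*$.

For $a\in\R_+^I$, define $a[e]_i\coloneqq\min_{g\in C_i(e)}a_g$. For every $z\ge0$,
\begin{equation}\label{eq:level}
\{e\in\Omega: a[e]_i>z\}=\spn_i\{g\in I: a_g>z\}.
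\end{equation}
Integrating over $z$ and using~\eqref{eq:mass} gives
\begin{equation}\label{eq:price}
\int a[e]_i\,d\mu(e)\le a(I).
\end{equation}

\begin{definition}
A \emph{splitting} for $(R,I)$ is a pair $a,b\in\R_+^I$ such that $a_g+b_g=w_g$ for all $g\in I$, and $a[f]_1+b[f]_2\ge w_f$ for all $f\in R\setminus I$.
\end{definition}

\begin{lemma}\label{lem:split}
For any nonnegative weights on $R$, a splitting for $(R,I)$ exists if and only if $I$ is optimal. If $(a,b)$ is such a splitting and $J$ is also optimal, then some splitting for $(R,J)$ defines the same functions $a[\cdot]_1$ and $b[\cdot]_2$ on $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $I$ is optimal, and let $a,b$ be the restrictions to $I$ of the vectors in Theorem~\ref{thm:frank}. Removing, adding or exchanging an element cannot increase the $w^i$-weight of $I$ in $\cM_i$. Hence $a,b\ge0$, and $w^1_f\le a[f]_1$ and $w^2_f\le b[f]_2$ for $f\in R\setminus I$. So $(a,b)$ is a splitting.

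Conversely, let $(a,b)$ be a splitting and let $J\subseteq R$ be common independent. By~\eqref{eq:level},
\begin{equation}\label{eq:count}
|\{e\in J: a[e]_1>z\}|\le|\{g\in I: a_g>z\}|\qquad\text{for all }z\ge0,
\end{equation}
and likewise for $b$. Therefore $w(J)\le\sum_{e\in J}(a[e]_1+b[e]_2)\le a(I)+b(I)=w(I)$.

If $J$ is optimal, then $a[e]_1+b[e]_2=w_e$ on $J$. Also,~\eqref{eq:count} is an equality for every $z$, since its two sides are right-continuous step functions with the same integral. So each level set in~\eqref{eq:level} is spanned by its intersection with $J$, and the same holds for $b$. The restrictions of $a[\cdot]_1$ and $b[\cdot]_2$ to $J$ thus extend to the original functions, and they form a splitting for $(R,J)$.
\end{proof}

\subsection{Extreme Splittings and Margins}

Let $I$ be optimal. The \emph{exchange digraph} of $R$ has vertex set $I+*$ and the following arcs:
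\begin{itemize}[itemsep=0pt]
\item for $f\in R\setminus I$, $h\in C_2(f)$ and $g\in C_1(f)$, an arc $h\to g$ with \emph{label} $f$ and length $w_f-w_h$;
\item for $g\in I$, an unlabelled arc $*\to g$ of length $0$ and an unlabelled arc $g\to *$ of length $-w_g$.
\end{itemize}
Loops and parallel arcs are allowed. A pair $(a,w-a)$ is a splitting exactly when $a_g-a_h$ is at least the length of every arc $h\to g$. In particular, no cycle has positive length.

The feasible vectors $a$ form a compact set that is closed under coordinatewise minimum and maximum. So there is a splitting $(p,\bar q)$ with least first component, and a splitting $(\bar p,q)$ with greatest first component. As for any system of difference constraints, $p_g$ is the maximum length of a simple path from $*$ to $g$.

From now on $R$ is generic, so it determines $I$. The \emph{margin} of $g\in I$ is $m_g\coloneqq\nu(R)-\nu(R-g)$. A superscript $e$ marks an object defined for $R-e$ and its optimal set, as in $p^e$, $\bar q^{\,e}$ and $m^e$.

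\begin{lemma}\label{lem:margin}
For every $g\in I$:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item every simple cycle through $g$ has length at most $-m_g$;
\item $p_g+m_g\le\bar p_g$;
\item $w_g-\bar q^{\,g}[g]_2\le p_g+m_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $m_g\le w_g$. Let $w'$ be obtained from $w$ by lowering $w_g$ by $m_g$, and let $J$ be the optimal subset of $R-g$. Both $I$ and $J$ are optimal in $R$ for $w'$. In the exchange digraph of $I$, passing to $w'$ lengthens the arcs leaving $g$ by $m_g$ and changes no other arc. No cycle becomes positive, which proves~(i).

Let $(a,b)$ be the splitting for $(R,I)$ and $w'$ with least first component. A simple path from $*$ to $g$ uses no arc leaving $g$, so $a_g=p_g$. Raising $a_g$ by $m_g$ gives a splitting for $w$, which proves~(ii).

By Lemma~\ref{lem:split}, the function $b[\cdot]_2$ also comes from a splitting for $(R,J)$ and $w'$. This is a splitting for $(R-g,J)$ and $w$. Hence $\bar q^{\,g}[g]_2\ge b_g=w_g-m_g-p_g$, which is~(iii).
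\end{proof}

Since $\bar p=w-q$, part~(ii) lets us define nonnegative vectors $d$ and $s$ on $I$ by
\begin{equation}\label{eq:decomp}
w_g=p_g+q_g+m_g+d_g,\qquad s_g\coloneqq p_g+d_g=\bar p_g-m_g .
\end{equation}
Exchanging the two matroids exchanges $p$ and $q$, and leaves $m$ and $d$ unchanged.

\subsection{The Tree of Tight Arcs}\label{sec:tree}

An arc $h\to g$ is \emph{tight} if its length equals $p_g-p_h$.

\begin{lemma}\label{lem:tree}
The tight arcs form a spanning arborescence rooted at $*$.
\end{lemma}

\begin{proof}
The length of a walk is the total weight of its labels minus the total weight of the tails of its arcs, and labels lie outside $I$. By genericity, no cycle has length zero, so the tight arcs form an acyclic digraph. Longest paths from $*$ are tight, so every vertex is reachable by tight arcs.

Two tight paths from $*$ to $g$ have the same length. By genericity they have the same inner vertices, and by acyclicity they visit them in the same order. Parallel arcs have different lengths, so the two paths coincide.
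\end{proof}

For every point $e\in\Omega$, define
\[
\eta_e\coloneqq w_e-\bar q[e]_2 .
\]
Each $f\in R\setminus I$ satisfies $\eta_f\le p[f]_1$. We call $f$ \emph{tight} if equality holds and \emph{loose} otherwise. This partitions $R$ into $I$, the set $T$ of tight points, and the set $L$ of loose points.

The tight points are exactly the labels in the tree. The tight arcs with label $f$ join every minimizer of $\bar q$ on $C_2(f)$ to every minimizer of $p$ on $C_1(f)$. By Lemma~\ref{lem:tree}, they have a common tail, which we denote by $h(f)$. Their heads form a nonempty set $\ch(f)\subseteq I$, the \emph{children} of $f$, and each child $g$ has $p_g=\eta_f$. Let $D(f)$ consist of the children of $f$ and all their descendants in the tree.

Deleting $f\in T$ does not change the optimal set $I$. The next lemma describes its effect on $p$.

\begin{lemma}\label{lem:delete}
Let $f\in T$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
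\item If $g\notin D(f)$, then $p^f_g=p_g$.
\item If $e\in R\setminus(I+f)$ and some minimizer of $\bar q$ on $C_2(e)$ lies outside $D(f)$, then $p^f[e]_1\ge\eta_e$. This applies whenever the label $e$ precedes $f$ on a path in the tree.
\item If $\eta_f>z$ and $p^f_g>z$ for all $g\in\ch(f)$, then $p^f[f]_1>z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting arcs can only lower $p$, and the tree path to a vertex outside $D(f)$ avoids the label $f$. This gives~(i).

For~(ii), let $h\notin D(f)$ be the minimizer and let $g\in C_1(e)$. The arc $h\to g$ gives $p^f_g\ge p_h+w_e-w_h=\eta_e$. If $e$ precedes $f$, then $h(e)$ is an ancestor of $h(f)$, so it lies outside $D(f)$.

For~(iii), let $g'\in C_1(f)$, so that $p_{g'}\ge\eta_f>z$. If $g'\notin D(f)$, apply~(i). Otherwise $g'$ descends from some $g\in\ch(f)$, along a tree path that avoids the label $f$. This path has length $p_{g'}-p_g=p_{g'}-\eta_f\ge0$. Hence $p^f_{g'}\ge p^f_g>z$.
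\end{proof}

\section{The Correlation Gap Bound for Two Matroids}\label{sec:bound}

Fix $t\in(0,1]$ and apply Section~\ref{sec:split} to $R=R_t$. Write $V=V(t)$ and $V'=V'(t)$, and let
\[
\Pi_1\coloneqq\E\,p(I),\qquad\Pi_2\coloneqq\E\,q(I),\qquad\Delta\coloneqq\E\,d(I),\qquad N\coloneqq\E\sum_{f\in R\setminus I}\eta_f^+ .
\]
By~\eqref{eq:deriv} and~\eqref{eq:mecke}, we have $tV'=\E\sum_{e\in R}(\nu(R)-\nu(R-e))=\E\,m(I)$. So~\eqref{eq:decomp} gives
\begin{equation}\label{eq:identity}
V=\Pi_1+\Pi_2+tV'+\Delta .
\end{equation}
We first bound $W$ in terms of $N$, and then bound $N$.

\subsection{Upper Bounding \texorpdfstring{$W$}{W}}

\begin{lemma}\label{lem:W}
We have $tW\le tV+tV'+(1-t)\Pi_1+N$.
\end{lemma}

\begin{proof}
Every point satisfies $w_e\le\bar q[e]_2+\eta_e^+$. By~\eqref{eq:price}, the first term integrates to at most $\bar q(I)=\nu(R)-p(I)$. Applying~\eqref{eq:mecke} with $k=1$ to the second term gives
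\[
tW\le t(V-\Pi_1)+\E\sum_{e\in R}\bigl(w_e-\bar q^{\,e}[e]_2\bigr)^+ .
\]
For $e\in I$, the summand is at most $p_e+m_e$ by Lemma~\ref{lem:margin}(iii). For $e\notin I$, the pair $(p,\bar q)$ is a splitting for $(R-e,I)$. Hence $\bar q^{\,e}\ge\bar q$, and the summand is at most $\eta_e^+$. The expected sum is therefore at most $\Pi_1+tV'+N$.
\end{proof}

\subsection{Upper Bounding \texorpdfstring{$N$}{N}}

\begin{lemma}\label{lem:N}
With $\beta\coloneqq2/(4-t)$, we have $N\le\Pi_1+\beta t(\Pi_1+\Delta)$.
\end{lemma}

We prove this one level at a time. Fix $z\ge0$ and let
\[
I_z=\{g\in I:p_g>z\},\qquad T_z=\{f\in T:\eta_f>z\},\qquad L_z=\{f\in L:\eta_f>z\}.
\]
An unlabelled tree arc ends at a vertex with $p_g=0$. So the sets $\ch(f)$ for $f\in T_z$ partition $I_z$, and
\[
\sigma\coloneqq|I_z|-|T_z|=\sum_{f\in T_z}(|\ch(f)|-1)\ge0 .
\]

Call $f\in R\setminus I$ \emph{redundant} if $s^f[f]_1>z$, and let $X$ be the number of redundant points. By~\eqref{eq:mecke}, \eqref{eq:level} and~\eqref{eq:mass},
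\begin{equation}\label{eq:Xupper}
\E X\le t\,\E\,\mu\{e\in\Omega:s[e]_1>z\}\le t\,\E\,|\{g\in I:s_g>z\}| .
\end{equation}
Every $f\in L_z$ is redundant. Indeed, deleting it leaves the tree intact, so $s^f\ge p^f=p$, and $p[f]_1>\eta_f>z$. Our task is to show that many tight points are redundant as well.

\subsubsection{Conditioning on the Skeleton}

The \emph{skeleton} of $R$ is $K\coloneqq I\cup T$. For a generic set $K$, let $\Lambda(K)=\{e\in\Omega:\eta_e<p[e]_1\}$, where $\eta$ and $p$ are computed for $K$.

\begin{claim}\label{clm:poisson}
The skeleton determines $I$, $p$ and the tree. Conditionally on the skeleton $K$, the set $L$ is a Poisson process whose intensity is $t\mu$ restricted to $\Lambda(K)$.
\end{claim}

\begin{proof}
Call a generic set \emph{reduced} if it has no loose points. We first show that $K\subseteq R$ is the skeleton of $R$ if and only if $K$ is reduced and $R\setminus K\subseteq\Lambda(K)$.

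The skeleton contains $I$ and all labels of the tree, so it has the same $I$, $p$ and tree as $R$. This proves one direction. Conversely, suppose that $K$ is reduced and $R\setminus K\subseteq\Lambda(K)$. The splitting $(p,\bar q)$ of $K$ is then a splitting for $R$, so the optimal sets agree by Lemma~\ref{lem:split}. It still has the least first component, because $R$ only adds constraints. Hence the loose points of $R$ are exactly those of $R\setminus K$.

For any measurable $\Phi\ge0$, this characterization and~\eqref{eq:mecke} give
\[
\E\,\Phi(K,L)=\sum_{k\ge0}\frac{t^k}{k!}\int_{\{K'\text{ reduced}\}}\E\bigl[\mathbf 1\{R_t\subseteq\Lambda(K')\}\,\Phi(K',R_t)\bigr]\,d\mu^k(K').
\]
The restrictions of $R_t$ to $\Lambda(K')$ and to its complement are independent. So the integrand equals
\[
\Pr[R_t\subseteq\Lambda(K')]\cdot\E\,\Phi\bigl(K',R_t\cap\Lambda(K')\bigr),
\]
which identifies the conditional law of $L$.
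\end{proof}

\subsubsection{Finding Redundant Tight Points}

For $g\in I_z$, follow the tree path from $*$ to $g$. The \emph{guardian} of $g$ is the first label $f$ on this path such that $f\in T_z$ and $g\in C_1(f)$. It exists because the last label has both properties. We call $g$ \emph{early} if its guardian is not the last label. Define
\begin{align*}
T^*&\coloneqq\{f\in T_z:\text{all children of $f$ are early}\},\\
T^\circ&\coloneqq\{f\in T_z\setminus T^*: |\ch(f)|=1\text{ and $f$ is not the guardian of any early element}\}.
\end{align*}
Let $G$ be the set of children of points in $T^\circ$, and let $Z\coloneqq I_z\setminus G$. All these sets are determined by the skeleton.

\begin{claim}\label{clm:Z}
We have $|Z|\le2|T^*|+3\sigma$.
\end{claim}

\begin{proof}
Let $T'$ be the set of points in $T_z\setminus T^*$ with at least two children. A point of $T_z$ outside $T^*\cup T'\cup T^\circ$ has one child and is the guardian of an early element. So the number of such points is at most the number of early elements. Every early element is a child of a point in $T^*\cup T'$, and each point of $T'$ has a child that is not early. Hence
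\[
|Z|\le\sum_{f\in T^*}2|\ch(f)|+\sum_{f\in T'}\bigl(2|\ch(f)|-1\bigr).
\]
The claim follows from $2k\le2+3(k-1)$ for $k\ge1$, and $2k-1\le3(k-1)$ for $k\ge2$.
\end{proof}

\begin{claim}\label{clm:redundant}
Every point of $T^*$ is redundant. A point $f\in T^\circ$ with child $g$ is redundant whenever $g\in C_1(\ell)$ for some $\ell\in L_z$.
\end{claim}

\begin{proof}
We use throughout that $s^f\ge p^f$. Let $f\in T^*$. The guardian of each child $g$ precedes $f$, so $p^f_g>z$ by Lemma~\ref{lem:delete}(ii). By Lemma~\ref{lem:delete}(iii), $f$ is redundant.

Now let $f\in T^\circ$, with $g$ and $\ell$ as in the statement. We must show that $s^f>z$ on all of $C_1(f)$. Consider first $g'\in C_1(f)-g$. Since $p_{g'}\ge\eta_f>z$, we have $g'\in I_z$. If $g'\notin D(f)$, then $p^f_{g'}=p_{g'}>z$. Otherwise, $f$ is a label on the tree path to $g'$, and it is not the last one. So $g'$ is early. Its guardian cannot be $f$, as $f\in T^\circ$, and must therefore precede $f$. Lemma~\ref{lem:delete}(ii) gives $p^f_{g'}>z$.

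It remains to consider $g$. Let $h$ minimize $\bar q$ on $C_2(\ell)$. If $h\notin D(f)$, then $p^f_g\ge\eta_\ell>z$ by Lemma~\ref{lem:delete}(ii). If $h\in D(f)$, then $h$ is $g$ or a descendant of $g$. The tree path from $g$ to $h$, followed by the arc $h\to g$ with label $\ell$, is a simple cycle in the exchange digraph of $R-f$. Its length is
\[
(p_h-p_g)+(w_\ell-w_h)=\eta_\ell-p_g .
\]
Lemma~\ref{lem:margin}(i), applied to $R-f$, gives $m^f_g\le p_g-\eta_\ell$. Since $(p,\bar q)$ is a splitting for $(R-f,I)$, we also have $\bar p^{\,f}_g\ge p_g$. Therefore
\[
s^f_g=\bar p^{\,f}_g-m^f_g\ge\eta_\ell>z .\qedhere
\]
\end{proof}

\subsubsection{The Rank of the Loose Points}

\begin{proof}[Proof of Lemma~\ref{lem:N}]
Every $\ell\in L_z$ has $p[\ell]_1>z$, so $C_1(\ell)\subseteq I_z=Z\cup G$. Thus $L_z$ is spanned by $Z$ together with those $g\in G$ that lie in $C_1(\ell)$ for some $\ell\in L_z$. There must be at least $r_1(Z\cup L_z)-|Z|$ such elements $g$. By Claim~\ref{clm:redundant},
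\begin{equation}\label{eq:Xlower}
X\ge|L_z|+|T^*|+r_1(Z\cup L_z)-|Z| .
\end{equation}

Condition on the skeleton $K$. By Claim~\ref{clm:poisson}, $L_z$ is a Poisson process with some intensity $\lambda\le t\mu$. Let $y=\lambda(\Omega)=\E[\,|L_z|\mid K]$. We bound the expected rank by the clock argument of~\cite{CCPV}. Let $Y_\tau$ be a Poisson process with intensity $\tau\lambda$, and put $\rho(\tau)=\E\,r_1(Z\cup Y_\tau)-|Z|$. Then $\rho(0)=0$, and~\eqref{eq:deriv} and~\eqref{eq:mass} give
\[
\rho'(\tau)=y-\E\,\lambda\bigl(\spn_1(Z\cup Y_\tau)\bigr)\ge y-t|Z|-t\rho(\tau).
\]
Hence $\rho(1)\ge\frac{1-e^{-t}}t\,(y-t|Z|)$. Since $\rho(1)\ge0$ and $\frac{1-e^{-t}}t\ge1-\frac t2>0$, we get
\[
\rho(1)\ge\Bigl(1-\frac t2\Bigr)(y-t|Z|)\ge\Bigl(1-\frac t2\Bigr)y-\frac{|Z|}2 ,
\]
where the last step uses $t(1-t/2)\le1/2$. Together with~\eqref{eq:Xlower} and Claim~\ref{clm:Z}, this yields
\[
\E[X\mid K]\ge\Bigl(2-\frac t2\Bigr)y+|T^*|-\frac{|Z|}2\ge\frac y\beta-\frac{3\sigma}2 .
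\]
As $\beta\le2/3$, it follows that $y\le\beta\,\E[X\mid K]+\sigma$. Add $|T_z|=|I_z|-\sigma$, take expectations, and apply~\eqref{eq:Xupper}:
\[
\E\bigl[|T_z|+|L_z|\bigr]\le\E|I_z|+\beta t\,\E\,|\{g\in I:s_g>z\}| .
\]
Integrating over $z\ge0$ gives $N\le\Pi_1+\beta t\,\E\,s(I)=\Pi_1+\beta t(\Pi_1+\Delta)$.
\end{proof}

\subsection{Putting Everything Together}

For a differentiable function $u$ on $[0,1]$, define
\[
\cL u(t)\coloneqq t^2(2-t)\,u'(t)+(8+4t-t^2)\,u(t).
\]
The following calculation is carried out in the appendix.

\begin{claim}\label{clm:calc}
For $t\in(0,1]$, we have $\cL\varphi(t)\le2t(4-t)$.
\end{claim}

\begin{proof}[Proof of Proposition~\ref{prop:poisson}]
Lemmas~\ref{lem:W} and~\ref{lem:N} give
\[
tW\le tV+tV'+(2-t+\beta t)\Pi_1+\beta t\Delta .
\]
By exchanging the matroids, the same holds with $\Pi_2$ in place of $\Pi_1$. Add the two inequalities, and substitute $\Pi_1+\Pi_2=V-tV'-\Delta$ from~\eqref{eq:identity}. The result is
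\[
2tW\le(2+t+\beta t)V+(1-\beta)t^2V'-(2-t-\beta t)\Delta .
\]
We may drop the last term, because $\Delta\ge0$ and $t+\beta t\le2$. Multiplying by $4-t$ gives
\[
\cL V(t)\ge2t(4-t)W\qquad\text{for all }t\in(0,1].
\]

Let $u=V-W\varphi$. Then $u(0)=0$, and $\cL u\ge0$ on $(0,1]$ by Claim~\ref{clm:calc}. Suppose that $u$ has a negative minimum on $[0,1]$, attained at $t_0$. Then $t_0>0$ and $u'(t_0)\le0$. Both coefficients of $\cL$ are positive at $t_0$, so $\cL u(t_0)<0$, a contradiction. Hence $u\ge0$.
\end{proof}

\section{Applications and an Upper Bound}\label{sec:apps}

The passage from the correlation gap to a CR scheme is the duality of~\cite{CVZ}. We carry it out with multiplicative weights.

\begin{proof}[Proof of Corollary~\ref{cor:crs}]
We may assume that $x_e>0$ for all $e$ and that $|E|\ge2$. For a probability vector $\theta$ on $E$, let $\pi_\theta(S)$ be a common independent subset of $S$ of maximum weight for the weights $\theta_e/x_e$, with a fixed rule for ties. By Theorem~\ref{thm:scaled},
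\begin{equation}\label{eq:avg}
\sum_{e\in E}\theta_e\Pr\bigl[e\in\pi_\theta(R(x))\mid e\in R(x)\bigr]\ge\varphi(1).
\end{equation}

Run the Hedge algorithm~\cite{FS} for $n$ rounds, with one expert for each element. Let $\theta^k$ be its distribution in round $k$. For each $e$, draw a fresh copy of $R(x)$ conditioned to contain $e$, and let the loss $\ell^k_e\in\{0,1\}$ indicate whether $\pi_{\theta^k}$ selects $e$ from it. The regret bound of Hedge states that, for every $e$ and every outcome,
\[
\frac1n\sum_{k=1}^n\ell^k_e\ \ge\ \frac1n\sum_{k=1}^n(\theta^k)^\top\ell^k-O\Bigl(\sqrt{\log|E|/n}\Bigr).
\]

The scheme picks $k$ uniformly at random and applies $\pi_{\theta^k}$ to the actual sample. The conditional probability that it selects $e$ is the expectation of the left-hand side. By~\eqref{eq:avg}, this is at least $\varphi(1)-O(\sqrt{\log|E|/n})$. Since $\varphi(1)>0.5206$, some $n=O(\log|E|)$ makes it at least $0.52$.
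\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exante}]
The ex-ante relaxation maximizes $\sum_e x_ew_e(x_e)$ over $x\in\cP$. Here $w_e(x_e)$ is the mean value of $e$ conditioned on its top $x_e$-quantile, with ties broken at random. Fix an optimal $x$. The elements whose values fall in these quantiles form a copy of $R(x)$. Select a common independent subset of them that is optimal for the weights $w_e(x_e)$. The choice depends only on $R(x)$, so its expected value is $F(x)$. Now apply Theorem~\ref{thm:scaled}.
\end{proof}

The upper bound is known, and we recall it for comparison.

\begin{proposition}[\cite{KS}; see \cite{GL,NV}]\label{prop:upper}
Let $\omega$ be the solution of $\omega=e^{-\omega}$. The infimum of $\CG(\nu_w)$ over all pairs of matroids and all weights is at most $2(1-\omega)-\omega^2<0.5441$.
\end{proposition}

\begin{proof}
Take the two partition matroids on the edges of $K_{n,n}$, with unit weights and $x_e=1/n$. A uniformly random perfect matching has marginals $x$, so $\hat\nu_w(x)=n$. By the cited results, the expected size of a maximum matching in $R(x)$ is $(2(1-\omega)-\omega^2+o(1))\,n$.
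\end{proof}

\section{Conclusion}

We showed that the worst-case correlation gap of weighted matroid intersection lies between $0.52$ and $0.5441$. Hence, for this class of constraints, offline contention resolution is strictly stronger than both its monotone and its random-order versions.

We expect the Karp--Sipser constant to be the true value, but our argument does not reach it. One visible loss is in~\eqref{eq:Xupper}. That bound remains valid if redundant elements of $I$ are counted too, yet we only exhibit redundant points outside $I$, since deleting an element of $I$ changes the exchange digraph. Beyond closing this gap, it would be interesting to obtain bounds for two matroids that improve with rank and girth, as in~\cite{HKLV}, and to allow $M^\natural$-concave objectives.

\appendix

\section{Omitted Proof}

\begin{proof}[Proof of Claim~\ref{clm:calc}]
Let $\psi(t)=t^3(2-t)/(1+t)^2$, so that $\varphi(t)=\frac t{1+t}+\frac8{97}\psi(t)$. Expanding gives
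\[
\cL\Bigl(\frac t{1+t}\Bigr)=\frac{t^2(2-t)+t(1+t)(8+4t-t^2)}{(1+t)^2}=2t(4-t)-\psi(t).
\]
It therefore suffices to show that $\cL\psi\le\frac{97}8\psi$. From $\frac{\psi'}{\psi}=\frac3t-\frac1{2-t}-\frac2{1+t}$, we obtain
\[
\frac{\cL\psi}{\psi}=8+10t-5t^2-\frac{2t^2(2-t)}{1+t}=12-5(1-t)^2+(1-t)\,\frac{1+2t-2t^2}{1+t}\,.
\]
On $[0,1]$, the last fraction is at most $3/2$. Hence
\[
\frac{\cL\psi}\psi\le12+\frac32(1-t)-5(1-t)^2\le12+\frac9{80}<\frac{97}8 .\qedhere
\]
\end{proof}

\end{document}
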